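\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\embeds}{\stackrel{s}{\hookrightarrow}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[A classification of infinite staircases]{A classification of infinite staircases in toric and rational symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

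\begin{abstract}
The function that records which ellipsoids embed in a symplectic four-manifold sometimes has infinitely many corners, and is then said to have an infinite staircase. We give a necessary and sufficient condition for this to happen. It holds for every convex toric domain, of finite or infinite type, and for every closed rational symplectic four-manifold, with no rationality assumption on the symplectic form. We also decide from which side the stairs accumulate. The accumulation point is always irrational, and every staircase has infinitely many steps coming from perfect classes.

For targets of finite type with algebraic weights, the condition reduces to a linear relation between the symplectic class, the first Chern class and finitely many perfect classes, and it is decidable. Such staircases are defined over real quadratic fields; all others have transcendental weights. Finally, on any blowup of the projective plane, the normalized symplectic classes with an infinite staircase form a null set of Hausdorff dimension at most two.
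\end{abstract}

\maketitle

\section{Introduction}

Whether one symplectic manifold embeds in another is a delicate matter already when the domain is a four-dimensional ellipsoid
\[
E(u,v)=\left\{(z_1,z_2)\in\C^2 : \pi|z_1|^2/u+\pi|z_2|^2/v<1\right\}.
\]
For a fixed symplectic four-manifold $X$, the answer is recorded by the \textbf{ellipsoid embedding function}
\[
c_X(a)=\inf\{\lambda : E(1,a)\embeds \lambda X\},\qquad a\ge 1.
\]
McDuff and Schlenk \cite{MS} computed it for the ball and found an infinite sequence of stairs built from Fibonacci numbers. One says that $X$ has an \textbf{infinite staircase} if $c_X$ fails to be smooth at infinitely many points.

Cristofaro-Gardiner, Holm, Mandini and Pires \cite{CGHMP} asked for a general theory of this phenomenon. How does one tell whether a given $X$ has a staircase? How common are staircases, and do they have a common origin? Why are the stairs made of horizontal segments and segments of lines through the origin? This paper answers these questions in the toric and rational setting.

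By a \textbf{target} we mean either a closed rational symplectic four-manifold or a convex toric domain. The latter is the preimage of a compact convex region of $\R^2_{\ge0}$, with nonempty interior, under the moment map of $\C^2$. A target has a weight vector $(b;b_1,b_2,\dots)$ with $b_1\ge b_2\ge\dots>0$ and $\sum b_i<\infty$. For a toric domain this is the negative weight expansion \cite{CG1,CGMM}. For a blowup of $\C P^2$ it lists the areas of the line and of the exceptional spheres, and for $S^2(\alpha)\times S^2(\beta)$ it is $(\alpha+\beta;\alpha,\beta)$. In the usual basis, with $L^2=1$ and $E_i^2=-1$, put
\[
\omega=bL-\sum b_iE_i,\qquad c_1=3L-\sum E_i,\qquad \per=c_1\cdot\omega,\qquad \vol=\omega^2 .
\]
The target has \textbf{finite type} if there are finitely many $b_i$. In that case we always blow down the exceptional classes of area zero. This changes none of $c_X$, $\per$ and $\vol$, and lets us regard $X$ as a closed manifold. We call $X$ \textbf{monotone} if it has finite type and $\omega$ is then a positive multiple of $c_1$.

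The volume gives the bound $c_X(a)\ge V(a):=\sqrt{a/\vol}$. When $\per\ge2\sqrt{\vol}$, let $a_0\ge1$ be the solution of
\[
a_0+1/a_0=\per^2/\vol-2 .
\]
The basic necessary condition for a staircase is the following.

\begin{theorem}[{\cite[Theorem 1.13 and \S1.3]{CGHMP}, \cite[\S1.2]{CGMM}}]\label{thm:acc}
If a target has an infinite staircase, then $\per\ge2\sqrt{\vol}$, the non-smooth points of $c_X$ converge to $a_0$, and $c_X(a_0)=V(a_0)$.
\end{theorem}

There is an \textbf{ascending} staircase if infinitely many non-smooth points lie to the left of $a_0$, and a \textbf{descending} one if infinitely many lie to the right.

Staircases have been found for the cube \cite{FM}, for two further ellipsoids \cite{CGK}, for certain irrational polydisks \cite{U}, for the monotone del Pezzo surfaces of degree at least five \cite{CGHMP,CV}, and for domains with arbitrarily long weight vectors \cite{CGMM}. A full classification is known for one-point blowups of $\C P^2$, through the series \cite{BHM,MM,MMW,MPW}, and for convex toric domains with smooth boundary \cite{CG2,CGMM}. Already for polydisks only partial results were available; see \cite{Ma1}.

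\subsection{Perfect classes and infinite staircases}

Write $w(u,v)=(w_1,w_2,\dots)$ for the side lengths of the squares that the Euclidean algorithm cuts from a $u\times v$ rectangle, and write $E_1',E_2',\dots$ for the classes of further blowups.

\begin{definition}
A \textbf{perfect class} is a triple $e=(A;p,q)$, where $A$ is an integral class of $X$ and $p,q$ are coprime positive integers, such that $A-\sum w_i(p,q)E_i'$ is an exceptional class. Its \textbf{center} is $p/q$. It is a \textbf{left} class if $p/q<a_0$ and a \textbf{right} class if $p/q>a_0$. It gives the lower bound
\[
c_X(a)\ge\mu_e(a):=\frac{\min(p,qa)}{\omega(A)},
\]
and we call it \textbf{tight} if $\mu_e(a_0)=V(a_0)$. We say that $c_X$ has a \textbf{step} at $p/q$ if $c_X=\mu_e$ near $p/q$.
\end{definition}

The perfect classes do not depend on the weights, and they can be listed by Cremona reduction. One family of targets will be exceptional: for $t>0$ let $Q_t$ be the five-point blowup with weight vector $(3+t;1+t,1,1,1,1)$.

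\begin{theorem}\label{thm:main}
A target $X$ has an infinite staircase if and only if all of the following hold.
\begin{enumerate}
\item[(S1)] $\per>2\sqrt{\vol}$ and $a_0$ is irrational.
\item[(S2)] $\mu_e(a_0)\le V(a_0)$ for every perfect class $e$.
\item[(S3)] $X$ does not have both a left tight class and a right tight class.
\item[(S4)] $X$ is not a scaling of any $Q_t$.
\end{enumerate}
\end{theorem}

The next theorem treats the two sides of $a_0$ separately and describes the stairs.

\begin{theorem}\label{thm:sides}
Let $X$ be a target satisfying {\rm(S1)} and {\rm(S2)}.
\begin{enumerate}[\rm(a)]
\item There is an ascending staircase if and only if there is no left tight class.
\item There is a descending staircase if and only if there is no right tight class, $X$ is not monotone, and $X$ is not a scaling of any $Q_t$.
\end{enumerate}
Each of these staircases, when it exists, contains infinitely many steps.
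\end{theorem}

\begin{remark}
Cristofaro-Gardiner, Magill and McDuff \cite[\S1.4]{CGMM} asked whether the accumulation point must be irrational, whether every staircase has infinitely many steps from perfect classes, and whether convex toric domains with a staircase can be classified. The two theorems answer all three questions affirmatively. Condition (S2) is equivalent to $c_X(a_0)=V(a_0)$, by Proposition~\ref{prop:kahler}. So (S1) and (S2) form the criterion that Magill, Pires and Weiler \cite{MPW} proved for one-point blowups, and (S3) and (S4) are exactly what must be added in general.
\end{remark}

\subsection{Algebraic weights and the size of the staircase locus}

Condition (S2) involves infinitely many classes. For algebraic weights it can be replaced by a single relation.

\begin{definition}
A target of finite type is \textbf{left monotone} if
\begin{equation}\label{eq:relation}
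\omega=x\,c_1+\sum_{j=1}^r x_jA_j,\qquad x>0,\quad x_j>0,\quad r\ge0,
\end{equation}
for distinct left tight classes $e_j=(A_j;p_j,q_j)$. \textbf{Right monotone} is defined in the same way with right tight classes.
\end{definition}

\begin{theorem}\label{thm:algebraic}
Let $X$ be a target of finite type whose weights are algebraic numbers. Then $X$ has an infinite staircase if and only if {\rm(S1)} and {\rm(S4)} hold and $X$ is left or right monotone. In that case $a_0$ is a quadratic irrational, a multiple of $\omega$ is defined over $\Q(a_0)$, and there is a staircase on only one side of $a_0$. There is an algorithm that decides from the weights whether $X$ has an infinite staircase.
\end{theorem}

In particular, the uncountably many two-sided staircases found in \cite{MMW} all occur at transcendental blowup sizes.

\begin{remark}
If the weights are rational and $a_0$ is irrational, no class is tight. So the targets of finite type with rational weights and a staircase are the monotone ones with $c_1^2\ge5$. By Pick's theorem, this special case is \cite[Conjecture 1.23]{CGHMP}.
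\end{remark}

Our last theorem measures how rare staircases are.

\begin{theorem}\label{thm:dimension}
For $n\ge1$, the set of $(b_1,\dots,b_n)\in\R^n$ for which $(1;b_1,\dots,b_n)$ describes a symplectic blowup of $\C P^2$ with an infinite staircase has Hausdorff dimension at most $\min(2,n-\frac12)$.
\end{theorem}

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the tools. In Section~\ref{sec:surfaces} we center the ellipsoid at the node of an anticanonical curve, and this settles the ascending staircases. Section~\ref{sec:dichotomy} contains the central estimate. It shows that either there are right perfect classes that are very nearly tight, or \eqref{eq:relation} holds. Section~\ref{sec:descending} analyzes \eqref{eq:relation} and completes the proof of Theorem~\ref{thm:sides}. Section~\ref{sec:rational} excludes rational accumulation points and proves Theorem~\ref{thm:main}. Theorems~\ref{thm:algebraic} and~\ref{thm:dimension} are proved in Section~\ref{sec:rare}.

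\subsection*{Relation to earlier work}
The idea of blowing up the node of a cubic, so that only $(-1)$-curves matter, is not new. It was used for valuations of the plane in \cite{DHKRS}, and McDuff and Siegel \cite{MSi1,MSi2} developed it for ellipsoid embeddings and perfect classes; see \cite{Ev} for the link with Seshadri constants. Lemma~\ref{lem:interior} and Proposition~\ref{prop:kahler} are versions of this idea. The piecewise linear functions of Section~\ref{sec:descending} come from the affine structure of a Looijenga pair \cite{GHK}. The class $G$ of Lemma~\ref{lem:ghost} plays the role of the overshadowing classes of \cite{BHM,MM}. Lattice point counts were first used at a rational accumulation point in \cite{CG2}. Theorem~\ref{thm:algebraic} parallels a theorem of Coskun, Huizenga and Woolf \cite{CHW} on slopes of exceptional bundles, with a different proof. We do not address Magill's conjecture \cite{Ma2} that full fillings at $a_0$ come from almost toric diagrams.

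\section{Preliminaries and tools}\label{sec:prelim}

By Theorem~\ref{thm:acc} we may assume from now on that $\per\ge2\sqrt{\vol}$. Define $h_0=(u_0,v_0)$ by
\[
u_0+v_0=\per,\qquad u_0v_0=\vol,\qquad u_0/v_0=a_0 .
\]

\subsection{Exceptional classes and embeddings}

An exceptional class is the class of a symplectically embedded $(-1)$-sphere in a finite blowup. The set of these is invariant under permuting the blowups, and distinct exceptional classes intersect non-negatively \cite[Proposition 1.2.12]{MS}. On a rational algebraic surface, total transforms of $(-1)$-curves are exceptional, and every exceptional class is effective by Riemann--Roch.

Let $\cR$ be the set of $(u,v)\in\R_{>0}^2$ such that $E(su,sv)\embeds X$ for all $s<1$. It is closed and stable under decreasing either coordinate. Its boundary point on the ray $u/v=a$ is $(a,1)/c_X(a)$. We use the following known results \cite{Mc1,Mc2,H,CG1,CGHMP,CGMM}.

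\begin{proposition}\label{prop:known}
Let $X$ be a target. For $u/v\in\Q$ put $\Omega=\omega-\sum w_i(u,v)E_i'$, where any number of zero weights may be appended.
\begin{enumerate}[\rm(a)]
\item For $u/v\in\Q$, we have $(u,v)\in\cR$ if and only if $uv\le\vol$ and $\Omega\cdot C\ge0$ for every exceptional class $C$.
\item If $X$ has finite type, $u/v\in\Q$, $(u,v)\in\partial\cR$ and $uv<\vol$, then $\Omega\cdot C=0$ for some exceptional class $C$ with $\omega\cdot C>0$.
\item If $X$ has finite type and $\omega$ is integral, there are integers $T_l\ge 0$ such that $(u,v)\in\cR$ if and only if $N_l(u,v)\le T_l$ for all $l\ge0$. Here $N_l(u,v)$ is the $(l+1)$st smallest of the numbers $iu+jv$, $(i,j)\in\Z_{\ge0}^2$.
\end{enumerate}
\end{proposition}

Part (c) is the criterion by ECH capacities: $T_l$ is the least value of $\omega(A)$ over the classes $A=\alpha L-\sum \beta_iE_i$ with $\alpha,\beta_i\in\Z_{\ge0}$ and $A^2+c_1\cdot A\ge2l$.

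The intersection form is Lorentzian. The \textbf{forward cone} consists of the classes $A$ with $A^2\ge0$ and $\omega\cdot A\ge0$. On it, $\omega(A)=\omega\cdot A$ is comparable to the Euclidean norm $\|A\|$. For $A,B,C$ in the forward cone,
\begin{equation}\label{eq:cone}
A\cdot B\ge\sqrt{A^2B^2},\qquad C^2\,(A\cdot B)\le2(A\cdot C)(B\cdot C).
\end{equation}
The second inequality holds because $A\mapsto 2(A\cdot C)C/C^2-A$ preserves the cone when $C^2>0$.

\subsection{Corners and steps}

A perfect class satisfies $A^2=pq-1$ and $c_1\cdot A=p+q$. The class $A$ lies in the forward cone and has non-negative multiplicities, so $p+q=O(\omega(A))$. In infinite type, call a perfect class \textbf{sorted} if the multiplicities of $A$ are decreasing. Sorting does not increase $\omega(A)$. In finite type, call every perfect class sorted. In both cases only finitely many sorted classes have $\omega(A)$ below a given bound.

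For $h=(u,v)$ and $m=(p,q)$ write $\langle m,h\rangle=\min(pv,qu)$. Let $\cP$ be the set of $h$ with $\langle (p,q),h\rangle\le\omega(A)$ for all perfect classes $(A;p,q)$. Then $\cR\subset\cP$; see \eqref{eq:pairings}. The class $e$ removes from $\cP$ the open quadrant above and to the right of its \textbf{corner}
\[
P_e=\big(\omega(A)/q,\ \omega(A)/p\big).
\]
Order points coordinatewise. A corner is \textbf{minimal} if it satisfies $uv<\vol$ and no other corner lies below it.

\begin{lemma}\label{lem:corners}
Every corner with $uv<\vol$ is greater than or equal to a minimal corner. Along any sequence of distinct minimal corners, $uv\to\vol$. If $P_e$ is minimal, $p>q$, and $\cR=\cP$ near $P_e$, then $c_X$ has a step at $p/q$.
\end{lemma}

\begin{proof}
By \eqref{eq:cone}, the product of the coordinates of $P_e$ is at least $(1-1/pq)\vol$. So for corners with $uv\le\vol-\eta$ both $pq$ and $\omega(A)$ are bounded, and only finitely many of them come from sorted classes. Every corner is greater than or equal to that of a sorted class. This proves the first two statements. It also shows that near a minimal corner only its own quadrant is removed, which proves the third.
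\end{proof}

To the right of $a_0$ we will work in the wedges
\[
\cW_\rho=\{(u,v)\in\R^2_{>0} : 0\le u-u_0\le\rho\,(v_0-v)\},\qquad 0<\rho<a_0 .
\]
On $\cW_\rho$ we have
\begin{equation}\label{eq:room}
\vol-uv\ge v_0(a_0-\rho)(v_0-v).
\end{equation}

\begin{lemma}\label{lem:wedge}
Suppose that $h_0\in\cP$, that there is no right tight class, and that $\cR\cap\cW_\rho=\cP\cap\cW_\rho$ near $h_0$. If there are corners $P_i$ in the interior of $\cW_\rho$ converging to $h_0$, then $c_X$ has infinitely many steps converging to $a_0$ from the right.
\end{lemma}

\begin{proof}
Choose minimal corners $P_i'=(u_i,v_i)\le P_i$. Then $v_i<v_0$, so $h_0\in\cP$ forces $u_i\ge u_0$. Equality would give a right tight class. Hence $P_i'$ is interior to $\cW_\rho$ and $u_i\to u_0$ strictly from above. By Lemma~\ref{lem:corners}, $P'_i\to h_0$ and these corners eventually give steps.
\end{proof}

Monotonicity of $c_X(a)$ and of $c_X(a)/a$ gives the effect of tight classes.

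\begin{lemma}\label{lem:tight}
Suppose $h_0\in\cR$. If $e$ is tight, then $c_X=\mu_e$ between $a_0$ and the center of $e$. So a left tight class excludes an ascending staircase, and a right tight class excludes a descending one. \qed
\end{lemma}

\subsection{Divisors on rational surfaces}

A \textbf{negative curve} is an irreducible curve of negative self-intersection.

\begin{lemma}\label{lem:mmp}
Let $Y$ be a smooth rational projective surface of Picard number at least $3$.
\begin{enumerate}[\rm(a)]
\item An ample $\Q$-class $N$ can be written $N=r\,c_1(Y)+\Gamma$, where $r>0$ and $\Gamma$ is a non-negative combination of negative curves. Moreover $N\cdot H\le3r$ for a nef integral class $H$ that either has $H^2=1$ or is the fiber class of a ruling.
\item Every big real class is a non-negative combination of $c_1(Y)$ and negative curves. A class that is non-negative on $c_1(Y)$ and on all negative curves is nef.
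\end{enumerate}
\end{lemma}

\begin{proof}
Run the minimal model program with scaling of $N$ \cite{BCHM}. It ends with a morphism $\pi:Y\to Y'$, where $Y'$ is $\C P^2$ or a Hirzebruch surface, and a number $r>0$. The class $\pi_*(N-rc_1)$ is zero in the first case and a non-negative multiple of the fiber in the second. Its pullback differs from $N-rc_1$ by an effective $\pi$-exceptional divisor. A ruling of $Y$ has a reducible fiber, which consists of negative curves. This proves (a), with $H$ the pullback of a line or of a fiber.

By (a), the closure of the convex cone spanned by $c_1(Y)$ and the negative curves contains all nef classes, hence all curves. An interior point of the closure of a convex set lies in the set. This proves (b).
\end{proof}

\section{Passing to anticanonical surfaces}\label{sec:surfaces}

Identify the smooth locus of a nodal plane cubic with $\C^*$, with a flex as origin, and blow up $n$ multiplicatively independent points on it. If $X$ has finite type, let $n$ be the number of weights and then contract the $(-1)$-curves of area zero. If $X$ has infinite type, $n$ will be taken as large as needed. Call the resulting surface $S$, and let $\omega_S$ be $\omega$ or its truncation. Then $c_1\cdot\omega_S\ge\per$ and $\omega_S^2\ge\vol$, with equality in finite type and in the limit $n\to\infty$.

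The cubic gives an irreducible nodal curve $D\subset S$ in the class $c_1$. \emph{Every curve on $S$ meets $D$}, since a curve disjoint from it would give a multiplicative relation among the points.

Near the node, $D$ is the union of two coordinate axes. So a unimodular subdivision of the first quadrant defines an iterated blowup $Y\to S$, which we call a \textbf{model}. We always include the rays $(1,2),(1,1),(2,1)$. Each primitive interior ray $m=(p,q)$ gives a curve $D_m$. The proper transform $D_0$ of $D$ corresponds to both axes. These \textbf{boundary curves} form a cycle whose class is $c_1(Y)$, and the pullback of $c_1(S)$ is $D_0+\sum(p+q)D_m$.

Given $h=(u,v)$, we only use models in which $h$ lies in a cone spanned by interior rays. Write $h=\sum h_m m$ in that cone, with $h_m=0$ for the other rays, and put
\[
W(h)=\sum_m\langle m,h\rangle D_m,\qquad \Omega(h)=\omega_S-W(h).
\]
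The usual toric computation gives $W(h)\cdot D_m=-h_m$ and $W(h)\cdot D_0=u+v$. In the basis of total transforms, $W(h)=\sum w_i(u,v)E_i'$, where the sum runs over those steps of the Euclidean algorithm that have been performed in the model. Thus $\Omega(h)^2\ge\omega_S^2-uv$, with equality if $h$ lies on a ray and in the limit of finer and finer models. For a ray $m$ and a class $A$ of $S$,
\begin{equation}\label{eq:pairings}
\begin{gathered}
\Omega(h)\cdot D_m=h_m,\qquad \Omega(h)\cdot D_0=c_1\cdot\omega_S-u-v,\\
\Omega(h)\cdot(A-W(m))=\omega(A)-\langle m,h\rangle .
\end{gathered}
\end{equation}

An \textbf{interior curve} is a negative curve of $Y$ that is not a boundary curve.

\begin{lemma}\label{lem:interior}
An interior curve is a $(-1)$-curve that meets the boundary once. Those that meet $D_0$ are $(-1)$-curves of $S$. Those that meet $D_m$ correspond bijectively to the perfect classes $(A;m)$ with $A\in H_2(S)$, and have class $A-W(m)$.
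\end{lemma}

\begin{proof}
An interior curve meets the boundary, so $c_1(Y)$ is positive on it, and adjunction gives the first claim. Its intersection numbers with the $D_m$ then give the form of its class. Conversely, if $(A;m)$ is perfect, then $C=A-W(m)$ is effective and $C^2<0$. So $C$ is negative on some negative curve. It is non-negative on the boundary curves, so this curve is interior, and hence exceptional. Positivity of intersections forces it to have class $C$.
\end{proof}

We use the same letter $e$ for a perfect class and its curve, and write $A_e$ and $m_e=(p_e,q_e)$ for its data. For an interior curve meeting $D_0$ we put $m_e=(0,1)$. Then $\langle m_e,\cdot\,\rangle=0$, and $A_e^2=p_eq_e-1$ still holds. By Lemma~\ref{lem:mmp}(b), a class on $Y$ is nef as soon as it is non-negative on boundary and interior curves. For instance, $\omega_S$ is nef.

\begin{proposition}\label{prop:kahler}
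If $h\in\cP$ and $u+v\le\per$, then $\Omega(h)$ is nef on every model and $h\in\cR$. In particular, {\rm(S2)} is equivalent to $h_0\in\cR$, and $c_X=\sup_e\mu_e$ on $[1,a_0)$.
\end{proposition}

\begin{proof}
Nefness follows from \eqref{eq:pairings}. To show $h\in\cR$ we may decrease $h$ slightly so that $u/v\in\Q$. A nef class has non-negative square and is non-negative on exceptional classes, so Proposition~\ref{prop:known}(a) applies, after letting $n\to\infty$ in infinite type. Finally, for $1\le a<a_0$, the ray $u/v=a$ crosses $uv=\vol$ before it reaches $u+v=\per$. So $\cP$ and $\cR$ agree on this ray.
\end{proof}

\begin{lemma}\label{lem:conic}
Suppose $h\in\cR$, $uv=\vol$, $u+v\le\per$ and $u/v\in\Q$. Then $X$ has finite type, and on a model containing the ray of $h$, the class $\Omega(h)$ is a positive multiple of the fiber class of a ruling.
\end{lemma}

\begin{proof}
Write $h=sm$ and $\Omega=\omega-W(h)$, so that $\Omega^2=0$. By \eqref{eq:pairings}, $c_1(Y)\cdot\Omega(h)\ge s$. For small $t>0$, choose $S$ with $\Omega(h)^2\le t$. Add a small ample class to $\Omega(h)+t\omega_S$ to get an ample $\Q$-class $N$ with $N^2=O(t)$. Take $r$ and $H$ from Lemma~\ref{lem:mmp}(a). Then $N^2\ge r\,c_1(Y)\cdot N\ge rs$, so
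\[
H\cdot\Omega+t\,H\cdot\omega\le H\cdot N\le 3r=O(t).
\]
Hence $\sigma=H\cdot\omega/\vol$ is bounded. It is also bounded away from $0$, as $H$ is a nonzero integral class in the forward cone. The class $H-\sigma\Omega$ is orthogonal to $\omega$, and $-(H-\sigma\Omega)^2\le2\sigma H\cdot\Omega\to0$. So along a sequence $t\to0$, the integral classes $H$ converge in norm to a positive multiple of $\Omega$. They are therefore eventually equal to it. Thus $\Omega$ has finitely many nonzero coordinates and $H^2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sides}(a)]
By Lemma~\ref{lem:tight} we may assume that there is no left tight class, and we must find infinitely many steps. Suppose that $a\in(1,a_0)$ is rational and $c_X(a)=V(a)$. By Lemma~\ref{lem:conic}, $\sqrt{\vol/a}$ is a rational multiple of $\per$. So all such $a$ lie in one class modulo rational squares. We can therefore choose points $h_i\notin\cR$ on the hyperbola $uv=\vol$, with $u<u_0$, converging to $h_0$.

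By Proposition~\ref{prop:kahler}, $h_i\notin\cP$. So there is a minimal corner $(u_i,v_i)$ strictly below $h_i$ in both coordinates. Since $u_i<u_0$, $h_0\in\cP$, and no left class is tight, we have $v_i>v_0$. Thus $v_i\to v_0$ strictly from above, and $(u_i,v_i)\to h_0$ by Lemma~\ref{lem:corners}. Since $u_i+v_i<\per$, Proposition~\ref{prop:kahler} and Lemma~\ref{lem:corners} show that these corners give steps.
\end{proof}

\section{A dichotomy at the accumulation point}\label{sec:dichotomy}

In this section $a_0$ is irrational and $h_0\in\cP$. For an interior curve $e$ put
\[
\ell(e)=\Omega(h_0)\cdot e=\omega(A_e)-\langle m_e,h_0\rangle\ge0,\qquad y(e)=p_ev_0-q_eu_0 .
\]
The tight classes are those with $\ell=0$, and the right classes are those with $y>0$. The behavior of $c_X$ to the right of $a_0$ depends on
\[
\kappa=\inf\{\ell(e)/y(e) : e\text{ a right perfect class}\}\in[0,\infty].
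\]
Let $\xi_e$ be the component of $A_e$ orthogonal to $\omega$. Since $p_eq_e\vol\ge\langle m_e,h_0\rangle^2$,
\begin{equation}\label{eq:xi}
|\xi_e|^2:=-\xi_e^2=\frac{\omega(A_e)^2}{\vol}-p_eq_e+1\le1+\frac{2\,\omega(A_e)\,\ell(e)}{\vol}.
\end{equation}

\begin{remark}\label{rem:mirror}
Neither this section nor Lemma~\ref{lem:phi} uses $a_0\ge1$. Exchanging $u$ with $v$ and $p$ with $q$ gives mirror statements, in which $a_0$ becomes $1/a_0$ and left and right are exchanged.
\end{remark}

\begin{proposition}\label{prop:steep}
Suppose $\kappa=0$ and there is no right tight class. Then there is a sequence of right perfect classes $(A;p,q)$ along which
\[
q\to\infty,\qquad 0<\ell/y\to0,\qquad y=O(1/q),\qquad \|A-(q/v_0)\,\omega\|=O(1).
\]
Their corners converge to $h_0$ and eventually satisfy $0<u-u_0<v_0-v$.
\end{proposition}

\begin{proof}
Choose sorted right classes with $\theta=\ell/y\to0$. As $\theta>0$, we have $\omega(A)\to\infty$. Put $z=pv_0/qu_0>1$, so that $\omega(A)=qu_0(1+\theta(z-1))$. From $p=O(\omega(A))$ we get $z=O(1+\theta z)$. So $z$ is bounded and $q\to\infty$. The inequality $(pq-1)\vol\le\omega(A)^2$ now gives, far enough along the sequence,
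\[
z(1-1/pq)\le(1+\theta(z-1))^2\le1+\tfrac12(z-1).
\]
Hence $z-1\le2z/pq$, that is, $y\le2v_0/q$. The bound on $A$ follows from \eqref{eq:xi}. The corner is $(u_0+\ell/q,\ v_0-(y-\ell)/p)$, which gives the last claim.
\end{proof}

The other case is the key to the classification. We write a small perturbation of $\Omega(h_0)$ as an effective divisor in which one boundary curve close to $h_0$ has a large coefficient. The hypothesis $\kappa>0$ then forces the coefficient of $D_0$ to stay away from zero, and we pass to the limit.

\begin{proposition}\label{prop:key}
If $\kappa>0$, then $X$ has finite type and is left monotone.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$, to be chosen in Step 2. Let $p/q>a_0$ be a convergent of $a_0$ with $q$ large, and put
\[
m=(p,q),\qquad y=pv_0-qu_0,\qquad t=\epsilon y/q,\qquad r=y\sqrt{\epsilon u_0/3}.
\]

\smallskip\noindent\textbf{Step 1: An effective divisor.}
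Form a model by repeatedly subdividing the cone that contains $h_0$. After enough steps, $m$ is a ray that does not bound this cone, and $-D_m^2=2+a'$, where $a'$ is the partial quotient following $p/q$. Since $p-qa_0<1/(a'q)$, we get $-D_m^2\le3v_0/(qy)$. Subdivide further, and enlarge $n$ in infinite type, until
\[
\Omega(h_0)^2+t\omega_S^2\le2t\,\vol\qquad\text{and}\qquad(1+t)\omega_S^2-\vol\le2t\,\vol .
\]
The class $N=\Omega(h_0)+t\omega_S$ has $N\cdot D_m=0$. Therefore
\[
(N-rD_m)^2\ge2t\,\vol-\frac{3r^2v_0}{qy}=t\,\vol>0,
\]
and $N-rD_m$ is big because it is positive on $\omega_S$. By Lemma~\ref{lem:mmp}(b) there is a finite sum
\begin{equation}\label{eq:decomp}
N=xD_0+\sum_{m'}\varphi(m')D_{m'}+\sum_{e\text{ interior}}x_e\,e
\end{equation}
with non-negative coefficients and $\varphi(m)\ge r$. Pushing forward to $S$ gives
\begin{equation}\label{eq:push}
(1+t)\,\omega_S=x\,c_1+\sum x_eA_e .
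\end{equation}
Pulling back again shows that the $\varphi(m')$ are the values of the homogeneous function
\begin{equation}\label{eq:varphi}
\varphi(h)=x(u+v)+\sum x_e\langle m_e,h\rangle-\langle h_0,h\rangle .
\end{equation}
Pair \eqref{eq:decomp} with the nef class $\Omega(h_0)$, and \eqref{eq:push} with $\omega_S$. This gives
\begin{equation}\label{eq:small}
\sum x_e\ell(e)\le2t\,\vol,\qquad \varphi(h_0)\le(1+t)\omega_S^2-\vol\le2t\,\vol .
\end{equation}

\smallskip\noindent\textbf{Step 2: A lower bound for $x$.}
We compare $v_0\varphi(m)$ with $q\varphi(h_0)$ term by term. The first term of \eqref{eq:varphi} contributes $xy$ to the difference, and the last contributes $0$. A curve $e$ contributes $x_e$ times
\[
\min(q_epv_0,\ p_eqv_0)-\min(q_equ_0,\ p_eqv_0).
\]
This vanishes unless $e$ is a right class, and then it is at most $q\,y(e)\le q\,\ell(e)/\kappa$. So \eqref{eq:small} gives
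\[
v_0r\le v_0\varphi(m)\le xy+2qt\,\vol\,(1+1/\kappa).
\]
Dividing by $y$, we obtain
\[
x\ge x_0:=v_0\sqrt{\epsilon u_0/3}-2\epsilon\,\vol\,(1+1/\kappa).
\]
Fix $\epsilon$ so that $x_0>0$. This bound does not depend on $m$. Now let $q\to\infty$, so that $t\to0$.

\smallskip\noindent\textbf{Step 3: The type is finite.}
Suppose not. Each $E_i$ with $i\le n$ is an interior curve with $\ell(E_i)=b_i$, and it meets the other interior curves non-negatively. Pairing \eqref{eq:push} with $E_i$ and using \eqref{eq:small} gives
\[
(1+t)b_i\ge x-x_{E_i}\ge x_0-2t\,\vol/b_i .
\]
In the limit, $b_i\ge x_0$ for every $i$. This contradicts $\sum b_i<\infty$.

\smallskip\noindent\textbf{Step 4: The limit.}
There are only finitely many tight classes. Indeed, on any model the tight curves and all but two boundary curves are orthogonal to the nef and big class $\Omega(h_0)$. They are therefore linearly independent in its orthogonal complement, which leaves room for at most $b_2(S)$ tight curves.

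Let $\eta>0$. By \eqref{eq:xi}, and because only finitely many interior curves have $\omega(A_e)\le2/\eta$, there is a constant $C_\eta$ with
\[
|\xi_e|\le\eta\,\omega(A_e)+C_\eta\,\ell(e)\qquad\text{whenever }\ell(e)>0 .
\]
By \eqref{eq:push}, both $x$ and $\sum x_e\omega(A_e)$ are bounded. With \eqref{eq:small}, this shows that $\sum_{\ell(e)>0}x_e\xi_e\to0$. Pass to a subsequence on which $x$ and the coefficients of the tight classes converge. In the limit, $xc_1+\sum_{e\text{ tight}}x_eA_e$ is a multiple of $\omega$, with $x\ge x_0$. Pairing with $\omega$ shows that the multiple is positive. All tight classes are left classes, because $\kappa>0$.
\end{proof}

\section{The existence of descending staircases}\label{sec:descending}

Until the proof of Theorem~\ref{thm:sides}(b), we assume that $X$ is left monotone, scaled so that $x=1$ in \eqref{eq:relation}. We allow $a_0$ to be rational, and we do not assume (S2). Put
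\[
d=c_1^2,\qquad m_j=(p_j,q_j),\qquad z_j=p_j/q_j,\qquad \Lambda=v_0-1 .
\]
We will see that $\Lambda$ is a unit, and that for irrational $a_0$ there is a descending staircase exactly when $\Lambda>1$. The difficulty is that the relevant corners can have $u+v>\per$, where Proposition~\ref{prop:kahler} does not apply.

\subsection{Balanced functions}

All models will contain the rays $m_j$. The curves $e_j$ are disjoint. For if two of them met, their sum would have non-negative square and be orthogonal to $\Omega(h_0)$, hence proportional to it. This is impossible, because on a fine model $\Omega(h_0)$ is positive on a boundary curve that neither of them meets.

For a homogeneous function $f$ on the quadrant with $f(1,0)=f(0,1)$, write $f(z)=f(z,1)$ and
\[
Z_f=f(0,1)D_0+\sum_mf(m)D_m+\sum_jf(m_j)e_j .
\]
Then $Z_f\cdot e_j=0$. If $f$ is linear on each of the two cones next to $m=(p,q)$, and $z=p/q$, then
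\begin{equation}\label{eq:bend}
q\,Z_f\cdot D_m=f'(z+)-f'(z-)+\sum_{j:\,m_j=m}q^2f(z).
\end{equation}
Accordingly, we call a continuous piecewise linear function on $[0,\infty)$ \textbf{balanced} if its slope changes only at the $z_j$, dropping by $q_j^2f(z_j)$ for each $j$. Let $\psi_0$ and $\psi_1$ be the balanced functions with
\[
\psi_0(z)=1+(2-d)z,\qquad\psi_1(z)=z\qquad\text{near }z=0 .
\]
If the rays next to the axes are $(1,i)$ and $(l,1)$, then $D_0^2=d-2-i-l$. Suppose $f$ is linear on the cone next to $(0,1)$ and equals $\alpha p-\beta q$ on the cone next to $(1,0)$. It follows that
\begin{equation}\label{eq:glue}
Z_f\cdot D_0=0\iff f=\alpha\psi_0+\beta\psi_1\text{ near }z=0 .
\end{equation}

On each interval of linearity, the map $(p,q)\mapsto q\,(\psi_0,-\psi_1)(p/q)$ is given by a matrix in $SL_2(\Z)$. This is clear near $z=0$, and crossing $z_j$ precomposes the map with an integral shear. Let $M$ be the matrix on the last interval.

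\begin{lemma}\label{lem:phi}
Let $\varphi(h)=u+v+\sum x_j\langle m_j,h\rangle-\langle h_0,h\rangle$.
\begin{enumerate}[\rm(a)]
\item $\varphi(z)=z-a_0$ for $z\ge a_0$. On $[0,a_0]$ the function $\varphi$ is concave and equals $\psi_0+a_0\psi_1$, and its last slope is $-\Lambda$. Moreover $x_j=\varphi(m_j)$ and $\Lambda a_0=1+\sum x_jp_j$.
\item Every perfect class $e$ other than the $e_j$ has $\ell(e)\ge\varphi(m_e)$, with equality if $e$ is disjoint from the $e_j$. So $h_0\in\cP$, and the $e_j$ are the only tight classes with center different from $a_0$.
\item $\Lambda+1/\Lambda\in\Z$ and $\psi_1(a_0)=1/\Lambda$. The ratio $\psi_1/\varphi$ increases from $0$ to $\infty$ on $[0,a_0)$.
\item If $\Lambda\ne1$, then $a_0$ is a quadratic irrational and $\omega$ is defined over $\Q(a_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pulling back \eqref{eq:relation} gives $\Omega(h_0)=D_0+\sum\varphi(m)D_m+\sum x_je_j$. Pairing with $e_j$ gives $x_j=\varphi(m_j)$, so $\Omega(h_0)=Z_\varphi$. Pairing \eqref{eq:relation} with $\omega$ and using tightness gives $\varphi(h_0)=0$. Part (a) now follows from the definition of $\varphi$ and \eqref{eq:glue}. Since $\varphi(0)=1$, the function $\varphi$ is positive away from $a_0$, and pairing $Z_\varphi$ with $e$ gives (b).

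By (a), the covector $p-a_0q$ is an eigenvector of $M$ with eigenvalue $-\Lambda$. So $\operatorname{tr}M=-\Lambda-1/\Lambda$ and $Mh_0=-h_0/\Lambda$, which gives $\psi_1(a_0)=1/\Lambda$. The Wronskian $\psi_1'\varphi-\psi_1\varphi'$ equals $1$ on $[0,a_0]$, and (c) follows. If $\Lambda\ne1$, then $M$ is hyperbolic, so its eigendirections are quadratic irrational. Finally $x_j=\varphi(m_j)\in\Z+\Z a_0$.
\end{proof}

\subsection{The overshadowing class}

Suppose $a_0>1$ is not an integer, and put $k=\lfloor a_0\rfloor$. On $[0,a_0]$ consider
\[
g=\psi_0+k\psi_1=\varphi-(a_0-k)\psi_1 .
\]
By Lemma~\ref{lem:phi}(c), $g$ has a single zero $z'\in(0,a_0)$, and $0<g\le\varphi$ on $[0,z')$. The number $z'$ is rational and the numbers $q_jg(z_j)$ are integers. So
\begin{equation}\label{eq:rho}
\rho:=1+\sum_{z_j<z'}p_jq_j\,g(z_j)\quad\text{is an integer with}\quad1\le\rho\le\Lambda a_0 .
\end{equation}

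\begin{lemma}\label{lem:ghost}
Take a model containing the rays with $p/q=z'$ and $p/q=k+1$. The curves $e_j$, $D_0$, and $D_m$ with $p/q\notin[z',k+1]$ can be contracted by a sequence of smooth blowdowns. Exactly one of the resulting exceptional classes, say $G$, contains $D_0$. For $h$ near $h_0$,
\[
\Omega(h)\cdot G=\rho\,(v_0-v)-(u-u_0).
\]
\end{lemma}

\begin{proof}
First contract the $e_j$. Assign to a ray $(p,q)$ the vector $q\,(g,\psi_1)(p/q)$ if $p/q\le z'$, and the vector $(p-kq,-q)$ if $p/q\ge k+1$. Both axes receive $(1,0)$, and the two extreme rays receive $(0,1)$ and $(1,-1)$. These vectors form a unimodular subdivision of the unimodular cone spanned by $(0,1)$ and $(1,-1)$. By \eqref{eq:bend} and \eqref{eq:glue}, the chain of boundary curves in question now has the same self-intersection numbers as the exceptional curves of this subdivision. So it blows down to a smooth point, and $D_0$ is contracted last because $(1,0)=(0,1)+(1,-1)$.

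In the total transform $G$ of this last curve, the ray $\alpha(1,-1)+\beta(0,1)$ has multiplicity $\min(\alpha,\beta)$. Thus $D_0$ has multiplicity $1$. The curve $e_j$ has multiplicity $q_jg(z_j)$ if $z_j<z'$, and $0$ otherwise. By \eqref{eq:pairings},
\begin{equation}\label{eq:areas}
\Omega(h)\cdot D_0=(v_0-v)-(u-u_0),\qquad\Omega(h)\cdot e_j=p_j(v_0-v),
\end{equation}
and $\Omega(h)$ vanishes on the contracted $D_m$. The formula follows.
\end{proof}

Near $h_0$, the class $G$ is the only obstruction that needs to be added to the perfect classes.

\begin{proposition}\label{prop:beyond}
Let $a_0>1$ be irrational, and let $0<\rho'\le\rho$ with $\rho'<a_0$. Then $\cR\cap\cW_{\rho'}=\cP\cap\cW_{\rho'}$ near $h_0$.
\end{proposition}

\begin{proof}
Let $h\in\cP\cap\cW_{\rho'}$ with $t=v_0-v$ small. After decreasing $v$ slightly, we may assume that $t>0$ and $u/v\in\Q$. Fix a model as in Lemma~\ref{lem:ghost}, with exceptional classes $G_1=G,G_2,\dots,G_s$. Refine the cone containing $h_0$ so that $h$ lies on a ray, and write $\Omega=\Omega(h)$. By Lemma~\ref{lem:ghost} and \eqref{eq:areas}, the numbers $\beta_i=\Omega\cdot G_i$ are non-negative and $O(t)$. By \eqref{eq:room}, $\Omega^2\ge ct$ for a constant $c>0$.

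The class $\Theta=\Omega+\sum\beta_iG_i$ vanishes on the contracted curves. On the other boundary and interior curves, both $\Omega$ and the $G_i$ are non-negative. So $\Theta$ is nef.

Let $C$ be an exceptional class other than the $G_i$. We must show that $\Omega\cdot C\ge0$. Put $\nu_i=C\cdot G_i\ge0$ and $B=C+\sum\nu_iG_i$. Then $B$ is effective and nonzero, and
\[
B^2=|\nu|^2-1,\qquad\Omega\cdot C\ge\Omega\cdot B-|\nu||\beta| .
\]
If $\nu=0$, then $\Omega\cdot C=\Theta\cdot C\ge0$. Otherwise $B$ lies in the forward cone. If $|\nu|^2\ge2$, then \eqref{eq:cone} gives $\Omega\cdot B\ge|\nu|\sqrt{ct/2}$, which exceeds $|\nu||\beta|$ for small $t$.

Finally, suppose that $|\nu|=1$ and $\Omega\cdot B<|\beta|=O(t)$. By \eqref{eq:cone}, $\Omega^2\,\omega(B)\le2\vol\,(\Omega\cdot B)$, so $\omega(B)$ is bounded independently of $h$. Write $B=B_0-\sum k_iE_i'$ with $B_0\in H_2(S)$. Then $\sum k_i^2=B_0^2\le\omega(B)^2/\vol$ is at most a fixed integer $n_0$, so at most $n_0$ of the $k_i$ are nonzero. By Cauchy--Schwarz,
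\[
\Omega\cdot B\ge\omega(B)\Big(1-\sqrt{(w_1^2+\dots+w_{n_0}^2)/\vol}\Big),\qquad w_i=w_i(u,v).
\]
As $a_0$ is irrational, $h_0$ has infinitely many weights, whose squares sum to $\vol$, and the first $n_0$ weights of $h$ converge to those of $h_0$. So the right side is bounded below by a positive constant. This is a contradiction for small $t$.
\end{proof}

Next we show that $G$ is never strong enough to hide a staircase.

\begin{lemma}\label{lem:cases}
Let $a_0>1$ be irrational. Then one of the following holds.
\begin{enumerate}[\rm(i)]
\item $X$ is monotone or is some $Q_t$, and $\Lambda\le1$.
\item $\Lambda>1$ and $\rho>a_0/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $r=0$ in \eqref{eq:relation}, then $X$ is monotone and $\Lambda=1/a_0$. Assume $r\ge1$, and let $z_1$ be the smallest center. Put $K=d-2$, so that $\varphi(z)=1+(a_0-K)z$ on $[0,z_1]$.

Suppose $\Lambda=1$. Then $M=-I$, because $a_0$ is irrational. So the slope of the concave function $\psi_1$ drops in total from $1$ to $0$. The first drop is $p_1q_1$, so $r=1$ and $m_1=(1,1)$. Then $0=\varphi(a_0)=4-d$. Hence $X$ is a five-point blowup, and $A_1$ is Cremona equivalent to $L-E_1$. Thus $X$ is some $Q_t$.

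Suppose now that $\Lambda\ne1$. By Lemma~\ref{lem:phi}(c), $\Lambda>2$ or $\Lambda<\frac12$. In view of \eqref{eq:rho}, it suffices to prove that
\[
\rho>a_0/2\qquad\text{or}\qquad\Lambda>a_0 .
\]
We may assume $a_0>2$. Tightness and \eqref{eq:cone} give $p_j^2v_0^2\ge(p_jq_j-1)u_0v_0$. So if $m_j\ne(1,1)$, then $a_0\le p_j^2/(p_jq_j-1)\le2z_j$, and hence $z_j>a_0/2>1$.

\smallskip\noindent\textbf{Case 1: $m_1=(1,1)$.}
Here $\varphi(1)=3-d+a_0$, and the slope of $\varphi$ on $(1,a_0)$ is at most $-1$. So $d\le4$. Then $g(1)=3-d+k\ge k-1>0$, and $\rho\ge k>a_0/2$.

\smallskip\noindent\textbf{Case 2: $m_1\ne(1,1)$ and $z_1<z'$.}
Then $\rho>p_1\ge z_1>a_0/2$.

\smallskip\noindent\textbf{Case 3: $m_1\ne(1,1)$ and $z_1\ge z'$.}
Then $g(z)=1+(k-K)z$ on $[0,z']$. So $K\ge k+1>a_0$ and $5\le d\le9$. Write $(p,q)=m_1$. By concavity, $0=\varphi(a_0)\le R(a_0)$, where
\begin{equation}\label{eq:R}
R(a)=a^2-Ka+1-\big(q+(a-K)p\big)(qa-p).
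\end{equation}
This polynomial has leading coefficient $1-pq<0$ and discriminant $\sigma(\sigma-4)$, where
\[
\sigma=(p+q)^2-d(pq-1)=(c_1\cdot A_1)^2-c_1^2A_1^2\ge0 .
\]
Since $R(a_0)\ge0$ and $a_0$ is irrational, the discriminant is positive, so $\sigma>4$. This excludes $d=9$, where $\sigma=0$. Now $\sigma$ is a square modulo $d$, and for $5\le d\le8$ every square has least residue at most $4$. Therefore $\sigma\ge d$, that is, $p^2+q^2\ge Kpq$.

It follows that $z_1>\gamma$, where $\gamma>1$ is the irrational number with $\gamma+1/\gamma=K$. We have $\varphi(\gamma)=\gamma(a_0-\gamma)$, and $\varphi$ is concave and not linear on $[\gamma,a_0]$. So $\Lambda>\gamma$. The integer $\Lambda+1/\Lambda$ is then at least $K+1$, and $\Lambda>K>a_0$.
\end{proof}

\subsection{Finding the steps}

\begin{proposition}\label{prop:descending}
Let $a_0>1$ be irrational. If $\Lambda\le1$, then $c_X(a)=(a+\rho)/(u_0+\rho v_0)$ on some interval $[a_0,a_0+\epsilon]$. If $\Lambda>1$, then $c_X$ has infinitely many steps converging to $a_0$ from the right.
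\end{proposition}

\begin{proof}
Suppose $\Lambda\le1$. Then $\rho<a_0$ by \eqref{eq:rho}, and $v_0\le2$. For a right class, Lemma~\ref{lem:phi} gives $\ell\ge p-a_0q\ge\frac12(pv_0-qu_0)$. So $\omega(A)\ge\frac12(pv_0+qu_0)\ge\sqrt{pq\,\vol}$, and the class removes no point with $uv\le\vol$. A left class has $\omega(A)\ge pv_0$, so it removes no point with $v\le v_0$. Thus $\cW_\rho\subset\cP$, and $\cW_\rho\subset\cR$ near $h_0$ by Proposition~\ref{prop:beyond}. The class $G$ shows that the edge $u-u_0=\rho(v_0-v)$ is the boundary of $\cR$ there.

Suppose $\Lambda>1$. Let $s>0$ be small, with $a_0+s\in\Q$. The balanced function $\varphi_s=\psi_0+(a_0+s)\psi_1$ is positive on $[0,a_0]$. Beyond $a_0$ it is linear and decreasing, and by Lemma~\ref{lem:phi}(c) it vanishes at $a_0+s/\Lambda^2+O(s^2)<a_0+s$. Put
\[
f(z)=\max\big(\varphi_s(z),\ z-a_0-s\big).
\]
The two branches cross at a single rational ray $m$, where $f<0$, and $f\ge0$ outside $(a_0,a_0+s)$. Take a model containing $m$. By \eqref{eq:bend} and \eqref{eq:glue}, $Z_f$ is positive on $D_m$ and zero on the other boundary curves. Hence $Z_f^2=f(m)\,Z_f\cdot D_m<0$, and $Z_f$ is not nef.

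The class $Z_f$ is pulled back from the surface obtained by contracting the $e_j$. By Lemma~\ref{lem:mmp}(b) on that surface, it is negative on some negative curve outside the boundary. The proper transform of this curve is an interior curve $e$. It is disjoint from the $e_j$, since otherwise its image would not be negative. So $f(m_e)=Z_f\cdot e<0$, and the center $p/q$ of $e$ lies in $(a_0,a_0+s)$.

By Lemma~\ref{lem:phi}(b), $\ell(e)=p-a_0q$. The corner of $e$ therefore satisfies
\[
u-u_0=\frac pq-a_0,\qquad\frac{u-u_0}{v_0-v}=\frac{p}{q\Lambda}.
\]
By Lemma~\ref{lem:cases} we can choose $\rho'$ with $a_0/\Lambda<\rho'<\min(\rho,a_0)$. As $s\to0$, these corners converge to $h_0$ in the interior of $\cW_{\rho'}$. Now apply Proposition~\ref{prop:beyond} and Lemma~\ref{lem:wedge}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sides}(b)]
A right tight class excludes a descending staircase by Lemma~\ref{lem:tight}. A monotone target is left monotone with $\Lambda=1/a_0$. The target $Q_t$ has $\omega=c_1+t(L-E_1)$ and $h_0=(2+2t,2)$. So $(L-E_1;1,1)$ is a left tight class, and $Q_t$ is left monotone with $\Lambda=1$. By Proposition~\ref{prop:descending}, neither has a descending staircase.

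Assume that none of these three cases occurs. If $\kappa=0$, then Propositions~\ref{prop:steep} and~\ref{prop:kahler} let us apply Lemma~\ref{lem:wedge} to $\cW_1$. If $\kappa>0$, then $X$ is left monotone by Proposition~\ref{prop:key}. It has $\Lambda>1$ by Lemma~\ref{lem:cases}, and Proposition~\ref{prop:descending} applies. In both cases there are infinitely many steps.
\end{proof}

\begin{example}
The case $r=1$ of \eqref{eq:relation} produces explicit staircases. Let $(A;p,q)$ be a perfect class on a rational manifold, with $p>q$ and $p^2+q^2>Kpq$, where $K=c_1^2-2$. The polynomial \eqref{eq:R} is positive at $p/q$, and its larger root $a$ is irrational. Put
\[
x_1=q+(a-K)p>0,\qquad\omega=c_1+x_1A,\qquad u_0=1+a+x_1p,\qquad v_0=u_0/a .
\]
The equation $R(a)=0$ gives $\omega(A)=pv_0$, $\per=u_0+v_0$ and $\vol=u_0v_0$. The class $\omega$ is positive on exceptional classes, so it is symplectic. It is left monotone with a single tight class, and it has a descending staircase at $a$. Exchanging $p$ and $q$ gives a right monotone class with an ascending staircase.

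For $(3L-2E_1;6,1)$ on the one-point blowup, the two classes have $b_1/b=3(7+\sqrt5)/44$ and $(3-\sqrt5)/2$. These are the endpoints of a blocked interval of \cite{BHM}. For $(L;2,1)$ on the five-point blowup, we find that $(5+\sqrt5;1,1,1,1,1)$ has a descending staircase at $(5+\sqrt5)/2$.
\end{example}

\section{Ruling out rational accumulation points}\label{sec:rational}

We need one lattice point count. For integers $k\ge1$ and $T\ge0$, and for $0<s<1$, let $n_T(s)$ be the number of $(i,j)\in\Z_{\ge0}^2$ with $(2+s)ki+(2-s)j\le T$.

\begin{lemma}\label{lem:count}
The function $n_T$ attains its minimum at all sufficiently small $s$.
\end{lemma}

\begin{proof}
The pair $(i,j)$ is counted when
\[
j\le\theta_i:=\frac T2-ki+\frac{s\,(T-4ki)}{2(2-s)} .
\]
Put $J=\lfloor T/2k\rfloor+1$. Then $n_T(s)\ge\sum_{i=0}^{J-1}(\lfloor\theta_i\rfloor+1)$, with equality for small $s$. Since $T\ge2k(J-1)$, we have $\theta_i+\theta_{J-1-i}\ge T-k(J-1)$. Pairing the terms gives
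\[
n_T(s)\ge\big\lceil\tfrac12J\,(T+1-k(J-1))\big\rceil .
\]
For small $s$ this is an equality. Indeed, if $T$ is odd, the $i$th term is $(T+1)/2-ki$. If $T$ is even, it is $T/2-ki$, increased by $1$ for the $\lceil J/2\rceil$ indices with $4ki\le T$.
\end{proof}

\begin{proposition}\label{prop:rational}
If $a_0$ is rational, then $X$ has no infinite staircase.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:acc} we may assume $h_0\in\cR$, and we need only look near $a_0$. Fix a model $Y_0$ containing the primitive ray $m_0$ of $h_0$. By Lemma~\ref{lem:conic}, $X$ has finite type, and after scaling $\Omega(h_0)$ is a fiber class $F$. Then $\omega$ is integral. By \eqref{eq:pairings} and $c_1(Y_0)\cdot F=2$, we have $h_0=2m_0$.

The boundary curves other than $D_{m_0}$ form a connected chain orthogonal to $F$, so they lie in one fiber. The other components of that fiber are interior curves. No two of them meet, since they would then form a whole fiber. So each meets the chain. None meets $D_0$, because $\omega$ is positive on the $(-1)$-curves of $S$. They are thus tight classes with center different from $a_0$. Pushing the fiber forward to $S$ gives $\omega=xc_1+\sum x_jA_j$ with positive coefficients.

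\smallskip\noindent\textbf{Step 1: The left side.}
Suppose $a_0>1$ and there is no left tight class. Then $X$ is right monotone. The mirror of Lemma~\ref{lem:phi}(a) gives $\Lambda\ge a_0>1$, which contradicts part (d). So there is a left tight class, and there is no ascending staircase.

\smallskip\noindent\textbf{Step 2: A linear bound on the right side.}
We claim that on some interval $[a_0,a_0+\epsilon]$, either $c_X$ is affine or
\begin{equation}\label{eq:gap}
c_X(a)\ge V(a)+\eta\,(a-a_0)\qquad\text{for some }\eta>0 .
\end{equation}
If there is a right tight class, then $c_X$ is affine there. Otherwise $X$ is left monotone, with $\Lambda=1$ by Lemma~\ref{lem:phi}(d). If $a_0$ is not an integer, then $\rho<a_0$ by \eqref{eq:rho}. The class $G$ gives $c_X(a)\ge(a+\rho)/(u_0+\rho v_0)$, which implies \eqref{eq:gap}.

If $a_0=k$ is an integer, then $h_0=(2k,2)$. The points $h_s=((2+s)k,2-s)$ correspond to the tangent line $(a+k)/4k$ of $V$ at $k$. The exceptional class $F-E'_{k+1}$ gives $c_X(a)\ge(a+k)/4k$ on $[k,k+1]$. So if $h_s\in\cR$ for all $0<s<1$, then $c_X$ is affine. If not, Proposition~\ref{prop:known}(c) gives an $l$ and an $s$ with $n_{T_l}(s)\le l$. By Lemma~\ref{lem:count}, $N_l(h_s)>T_l$ for all small $s$. The lower bound $N_l(a,1)/T_l$ for $c_X$ is affine on some interval $[k,k+\epsilon]$, and it lies strictly above the tangent line for $a>k$. This again gives \eqref{eq:gap}.

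\smallskip\noindent\textbf{Step 3: Finitely many obstructions.}
Assume \eqref{eq:gap}. Let $a>a_0$ be rational and close to $a_0$, and put $h=(a,1)/c_X(a)$. Let $\Omega=\Omega(h)$ on the smallest refinement of $Y_0$ containing the ray of $h$. Then $\Omega^2\ge c\,(a-a_0)$ for a constant $c>0$. Also $F\cdot\Omega=O(a-a_0)$, because $c_X(a_0)\le c_X(a)\le c_X(a_0)\,a/a_0$.

Take $C$ as in Proposition~\ref{prop:known}(b), and let $\nu=C\cdot F\ge0$. If $\nu\ge1$, then $C+F/2\nu$ lies in the forward cone. Applying \eqref{eq:cone} to this class, $F$ and $\Omega$ gives $\nu^2\Omega^2\le(F\cdot\Omega)^2$, which is impossible for $a$ close to $a_0$. So $C\cdot F=0$.

The lattice $F^\perp/\Z F$ is negative definite, and $c_1\cdot C=1$. So $C$ is either one of finitely many classes on $Y_0$, or $F-E_i'$ for one of the new blowups. In the second case $E'_i$ must carry the largest new weight, which is a linear function of $h$. In all cases $c_X(a)$ equals the value at $a$ of one of finitely many affine functions. By continuity, $c_X$ has finitely many non-smooth points near $a_0$.
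\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If there is a staircase, then (S1) and (S2) hold by Theorem~\ref{thm:acc} and Proposition~\ref{prop:rational}. Conditions (S3) and (S4) follow from Theorem~\ref{thm:sides}, since $Q_t$ has a left tight class.

Conversely, assume (S1)--(S4). If there is no left tight class, there is an ascending staircase. If there is one, then there is no right tight class, and $X$ is not monotone by Lemma~\ref{lem:phi}(b). So there is a descending staircase.
\end{proof}

\section{Why infinite staircases are rare}\label{sec:rare}

In this section $X$ has finite type. We begin with a consequence of Section~\ref{sec:descending}.

\begin{lemma}\label{lem:quadratic}
If $X$ satisfies {\rm(S1)} and {\rm(S4)} and is left or right monotone, then it has a staircase on exactly one side of $a_0$. Moreover $a_0$ is a quadratic irrational, and a multiple of $\omega$ is defined over $\Q(a_0)$.
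\end{lemma}

\begin{proof}
Conditions (S2) and (S3) hold by Lemma~\ref{lem:phi}(b) and its mirror. Either $X$ is monotone or it has a tight class, so Theorems~\ref{thm:main} and~\ref{thm:sides} give the first claim. In the left monotone case, $\Lambda\ne1$ by the proof of Lemma~\ref{lem:cases}. In the right monotone case, the mirror of Lemma~\ref{lem:phi}(a) gives $\Lambda\ge a_0>1$. Now apply Lemma~\ref{lem:phi}(d).
\end{proof}

\subsection{Transcendence}

We use Schmidt's subspace theorem \cite{Sch}. If $\lambda_1,\dots,\lambda_k$ are independent linear forms in $k$ variables with real algebraic coefficients, and $\delta>0$, then the integer vectors $\mathbf x$ with $|\lambda_1(\mathbf x)\cdots\lambda_k(\mathbf x)|<\|\mathbf x\|^{-\delta}$ lie in finitely many proper rational subspaces.

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
We claim that if the weights are algebraic and (S1)--(S3) hold, then $X$ is left or right monotone. By Remark~\ref{rem:mirror} we may assume that there is no right tight class. By Proposition~\ref{prop:key} it is enough to exclude $\kappa=0$.

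Suppose $\kappa=0$, and regard the classes of Proposition~\ref{prop:steep} as vectors $(A,p,q)$ in $H_2(S;\Q)\oplus\Q^2$. Let $U$ be a rational subspace of least dimension $k$ containing infinitely many of them. These vectors stay at bounded distance from the ray of the algebraic vector $e_\infty=(\omega,u_0,v_0)$, so $e_\infty\in U\otimes\R$. The forms
\[
\lambda_1=\omega(A)-qu_0,\qquad\lambda_2=pv_0-qu_0
\]
have algebraic coefficients and vanish at $e_\infty$. They are independent on $U$, because $\lambda_1/\lambda_2=\ell/y$ tends to zero through nonzero values. Complete them to a basis $\lambda_1,\dots,\lambda_{k-1}$ of the algebraic forms on $U$ that vanish at $e_\infty$, and put $\lambda_k=q$. Along the sequence, $\lambda_1$ and $\lambda_2$ are $O(1/q)$, and $\lambda_3,\dots,\lambda_{k-1}$ are bounded. So the product of all the forms is $O(1/q)$. By the subspace theorem, infinitely many of the vectors lie in a proper subspace of $U$. This contradiction proves the claim.

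The claim, Theorem~\ref{thm:main} and Lemma~\ref{lem:quadratic} give everything except the algorithm. For that, check (S1) directly and (S4) by Cremona reduction. Then list the perfect classes one at a time. Stop on finding a violation of (S2), or tight classes on both sides, or a relation \eqref{eq:relation} among tight classes on one side. Each test is a finite computation with algebraic numbers. By the claim one of the three outcomes occurs, and there is a staircase exactly in the third case.
\end{proof}

\subsection{Counting perfect classes}

Let $S$ be the $n$-point blowup of Section~\ref{sec:surfaces}. The rays in the interior of its forward cone form a hyperbolic space $\mathbb H^n$.

\begin{lemma}\label{lem:few}
Let $\mathcal K\subset\mathbb H^n$ be compact. For $p+q>3$, the number of perfect classes $(A;p,q)$ with the ray of $A$ in $\mathcal K$ is $O\big((\log(p+q))^{n+1}\big)$.
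\end{lemma}

\begin{proof}
Let $Y$ be the smallest model containing $m=(p,q)$, so that $D_m^2=-1$. For such a perfect class $e$, the curve $e+D_m$ is a fiber of a ruling. The two neighbors of $D_m$ are sections. The remaining boundary curves form a chain in a single fiber. As in Proposition~\ref{prop:rational}, the rest of that fiber consists of disjoint interior curves attached to the chain. Every further reducible fiber is a pair of interior curves, one meeting each section. By counting the Picard number, there are at most $n+1$ attached curves, and their number determines the number of pairs.

The boundary curves and the components of reducible fibers generate $H_2(Y)$. Their intersection matrix is determined by the list of components of the chain to which curves are attached. So two perfect classes with the same list differ by an isometry of $H_2(Y)$ that fixes all boundary classes. It restricts to an isometry of $H_2(S)$. Only finitely many such isometries move a point of $\mathcal K$ into $\mathcal K$, so each list accounts for a bounded number of classes.

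It remains to count lists. Suppose $e'$ is attached to the middle one of three consecutive $(-2)$-curves $C_1,C_2,C_3$ of the chain. Then $2e'+C_1+2C_2+C_3$ has square zero and is the whole fiber, so the chain has only three components. In every other case the attachments occur at or next to an end of the chain or a curve whose self-intersection is not $-2$. The number of such positions is at most a constant times the length of the continued fraction of $p/q$, which is $O(\log(p+q))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
Normalize $b=1$. By Lemma~\ref{lem:quadratic}, only countably many classes with a staircase are left or right monotone. For each of the others, (S3) and Propositions~\ref{prop:steep} and~\ref{prop:key}, or their mirrors, give infinitely many perfect classes with
\begin{equation}\label{eq:approx}
\Big\|\omega-\frac{A}{A\cdot L}\Big\|\le\frac Cq,\qquad\Big|a_0(\omega)-\frac pq\Big|\le\frac C{q^2}.
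\end{equation}
By countable stability of Hausdorff dimension, we may fix $C$. We may also confine $\omega$ to a compact set on which $\vol>0$, $a_0>1$, and $\omega$ is not proportional to $c_1$. There $a_0$ is a submersion.

By Lemma~\ref{lem:few}, the number of relevant perfect classes with $q\le Q$ is $O(Q^{2+\epsilon})$ for every $\epsilon>0$. Each confines $\omega$ to a ball of radius $C/q$. So the dimension is at most $2$.

If $n=2$, the set \eqref{eq:approx} is covered by $O(q)$ balls of radius $q^{-2}$, and the dimension is at most $3/2$.

If $n=1$, the set \eqref{eq:approx} has length $O(q^{-2})$. Write $A=\alpha L-\beta E_1$. Eliminating $p$ from $c_1\cdot A=p+q$ and $A^2=pq-1$ gives
\[
(\alpha-\beta-q)(\alpha+\beta-2q)=q^2-1 .
\]
By the divisor bound there are $O(q^\epsilon)$ classes for each $q>1$, and the dimension is at most $1/2$.
\end{proof}

\end{document}
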